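\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,tikz-cd}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\PP}{\mathcal P}
\newcommand{\St}{\mathcal S}
\newcommand{\OO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Stability manifolds and commutative endomorphisms]{The stability manifold of an abelian variety with commutative endomorphisms}
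\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complex abelian variety whose endomorphism algebra is commutative and whose algebraic classes are generated by divisors. Every simple abelian variety of odd prime dimension is an example. We show that a connected component of the space of stability conditions on $D^b(A)$ is the universal cover of a space of stable polynomials in several variables. This proves, in every dimension, the analogue for $A$ of Kontsevich's conjecture on powers of an elliptic curve. The proof passes through reduction modulo $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Bridgeland~\cite{Br07} attached to a smooth projective variety $X$ a complex manifold $\Stab(X)$ of stability conditions, on which the central charge gives local coordinates. By a recent theorem of Li~\cite{Li26}, stability conditions always exist. The next problem is to say which central charges occur. This amounts to finding the optimal inequalities of Bogomolov--Gieseker type for semistable objects.

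For abelian varieties, a component of $\Stab(X)$ has been described for elliptic curves~\cite{Br07}, for surfaces~\cite{Br08}, for threefolds of Picard rank one~\cite{BMS,FLZ}, and, by Haiden and Sung~\cite{HS}, for the cube of an elliptic curve without complex multiplication. The last result is the three-dimensional case of a conjecture of Kontsevich. We know of no such description in the literature for an abelian variety of dimension at least four.

Here we give one in every dimension and every Picard rank, for a class of abelian varieties defined by conditions on their endomorphisms and algebraic classes. No further genericity is assumed.

\subsection{Main result}

For $\mathbf d=(d_1,\ldots,d_r)$, let $\St(\mathbf d)$ be the set of polynomials $P\in\mb C[x_1,\ldots,x_r]$ of degree at most $d_j$ in $x_j$ such that
\[
\inf_{\im x_1\leq 0,\ldots,\im x_r\leq 0}\ \frac{|P(x)|}{\prod_j(1+|x_j|)^{d_j}}>0 .
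\]
We call these polynomials \emph{stable}. They form an open set with the homotopy type of a circle.

Let $A$ be an abelian variety of dimension $g$ with an ample class $H$. Let $F\subset\End^0(A)\coloneqq\End(A)\otimes\mb Q$ be a commutative unital subalgebra which is fixed pointwise by the Rosati involution. Then $F\otimes\mb R\cong\mb R^r$, and the idempotents split $H$ as a sum $D_1+\dots+D_r$ of real nef classes. Let $g_j$ be the largest integer with $D_j^{g_j}\neq0$, and let $\Lambda_F$ be the lattice which records the intersection numbers of Chern characters with monomials in the $D_j$. A central charge $Z\in\Hom(\Lambda_F,\mb C)$ is the same thing as the polynomial
\[
P_Z(x)\coloneqq Z\left(e^{x_1D_1+\dots+x_rD_r}\right),
\]
of degree at most $g_j$ in $x_j$. See Section~\ref{sec:lattice} for details.

\begin{theorem}\label{thm:main}
Let $A$ be any complex abelian variety, and let $H$ and $F$ be as above. There is a commutative diagram
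\[
\begin{tikzcd}
\widetilde{\St}(g_1,\ldots,g_r)\arrow[r,hook,"s"]\arrow[d] & \Stab_{\Lambda_F}(A)\arrow[d]\\
\St(g_1,\ldots,g_r)\arrow[r,hook] & \Hom(\Lambda_F,\mb C)
\end{tikzcd}
\]
in which the left map is the universal covering and $s$ identifies its source with a connected component of $\Stab_{\Lambda_F}(A)$.
\end{theorem}

In the following situation $\Lambda_F$ is the whole numerical Grothendieck group.

\begin{corollary}\label{cor:main}
Suppose that $\End^0(A)$ is commutative and that the algebraic classes on $A$ are generated by divisors. Let $F$ consist of all symmetric elements, so that $r$ is the Picard rank. Then $\widetilde\St(g_1,\ldots,g_r)$ is a connected component of the space of numerical stability conditions on $A$ with the full support property. The hypotheses hold if
\begin{enumerate}
\item $A$ is simple of odd prime dimension, or
\item $\End^0(A)$ is a totally real field of degree $r$ and $g/r$ is odd.
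\end{enumerate}
\end{corollary}

The component has dimension $\prod_j(g_j+1)$. In case (2) this is $(g/r+1)^r$, and it reaches $2^g$ for $r=g$.

\subsection{Mirror symmetry motivations}

Kontsevich's conjecture, as formulated in~\cite{Hai,HS}, concerns a symplectic torus. It predicts that the central charges of stability conditions fill out a component of the set of primitive middle-degree forms which vanish on no Lagrangian subspace. Under mirror symmetry, linear Lagrangians correspond to semi-homogeneous objects. In this form the prediction makes sense for any abelian variety whose algebraic classes are generated by divisors: a stability condition should deform until its central charge vanishes on a real limit of semi-homogeneous classes.

In the setting of Corollary~\ref{cor:main}, these classes are the $e^{x_1D_1+\dots+x_rD_r}$ with $x\in\mb R^r$, together with their limits at infinity. The set $\St(g_1,\ldots,g_r)$ is the component of the non-vanishing locus which contains $\prod_j(x_j-i)^{g_j}$. So the corollary is exactly the predicted statement. The multiples of the geometric central charges $\int e^{-B-i\omega}\ch$ account for only $r+1$ of the $\prod_j(g_j+1)$ dimensions.

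\subsection{Outline of argument}

The known construction which gives sharp inequalities, that of Liu~\cite{Liu}, needs a projection to a curve. A simple abelian variety of dimension at least two has none. We would like at least to split each $D_j$ into $g_j$ nef classes of square zero, but in general $\NS(A)_{\mb R}$ contains no such classes. The main observation of this paper is that they always appear after reduction modulo $p$, by Tate's theorem on endomorphisms. The proof has four parts.

Part~\ref{part:poly} sets up the correspondence between central charges and polynomials.

Part~\ref{part:elliptic} treats powers of an elliptic curve. Proposition~\ref{prop:elliptic} shows that every stable multi-affine polynomial is a central charge. The point is Lemma~\ref{lem:disc}, which converts the existence of stability conditions in one dimension into a quadratic form strong enough for the next.

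Part~\ref{part:rm} treats the case $r=g$, in any characteristic other than two. In Proposition~\ref{prop:rm} we approximate the classes $D_j$ by ample ones, restrict from a product of projective spaces, and remove the error by isogenies.

Part~\ref{part:proof} reduces $A$ to $\overline{\mb F}_p$, where $F$ extends to an algebra of degree $g$. The Grace--Walsh--Szeg\H o theorem shows that a stable central charge on $A$ remains stable in the $g$ new variables. Part~\ref{part:rm} then gives a stability condition on the reduction, and Proposition~\ref{prop:lift} lifts it to $A$.

\subsection{Relation to other works}

The constructions of~\cite{Li26,LLL} give stability conditions near the large volume limit on any projective variety, and the full support property was established in~\cite{Che,GRRZ}. These works do not locate the boundary of the stability manifold. Real-rooted polynomials in one variable were introduced into the subject by Li~\cite{Li25}. The action of isogenies on stability conditions and the role of semi-homogeneous bundles go back to Polishchuk~\cite{Pol14}.

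We borrow several methods. In Part~\ref{part:elliptic} we deform Liu's product stability conditions along a quadratic form and then compare different projections, as in~\cite{HS,LMPSZ}. The passage from powers of an elliptic curve to projective spaces and their subvarieties is due to Li~\cite{Li26}, with a version for products in~\cite{Che}. The uniqueness argument of Section~\ref{sec:unique} adapts that of~\cite{LMPSZ}, with ample divisors in place of fibres. A deformation theorem of the type of Proposition~\ref{prop:lift} has been announced by Macr\`i, Perry and Stellari; see the introduction of~\cite{LMPSZ}. We include a proof, based on Langton's elementary modifications~\cite{Lan,AP}.

\subsection{Further directions}

We do not prove Kontsevich's original conjecture, in which the endomorphism algebra is a matrix algebra. For the $n$-th power of an elliptic curve, Theorem~\ref{thm:main} settles it only for lattices attached to commutative subalgebras, which have rank at most $2^n$. For $n=3$ one of these already carries the fundamental domain of~\cite{HS}.

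We also do not treat central charges which involve exceptional Hodge classes, and we do not address whether the stability manifold has other components.

\part{Central charges and stable polynomials}\label{part:poly}

\section{The lattice \texorpdfstring{$\Lambda_F$}{of a commutative algebra}}\label{sec:lattice}

In Parts~\ref{part:poly}--\ref{part:rm} the ground field is algebraically closed of characteristic different from two. All functors are derived, and cycle classes are taken modulo numerical equivalence.

Let $(A,H,F)$ be as in the introduction. The polarization identifies the symmetric elements of $\End^0(A)$ with $\NS(A)_{\mb Q}$, and we write $a\mapsto H_a$ for this map~\cite[\S\S20--21]{Mum}. The Rosati involution is positive, so $F$ is a product of totally real fields. For $a\in F$, the class $H_a$ is ample exactly when $a$ is totally positive. Let $e_1,\ldots,e_r$ be the primitive idempotents of $F\otimes\mb R$ and put $D_j\coloneqq H_{e_j}$. Let $R$ be the $\mb Q$-algebra of classes generated by the $H_a$ with $a\in F$.

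\begin{lemma}\label{lem:algebra}
The idempotent $e_j$ has even rank $2g_j>0$ on $\ell$-adic $H^1$, and
\[
R_{\mb R}=\mb R[D_1,\ldots,D_r]/(D_1^{g_1+1},\ldots,D_r^{g_r+1}),\qquad \int_A\prod_j \frac{D_j^{g_j}}{g_j!}=\frac{H^g}{g!}>0.
\]
\end{lemma}

\begin{proof}
The $e_j$ have algebraic coefficients, so they act on $H^1=H^1(A,\overline{\mb Q}_\ell)$ once we embed $\overline{\mb Q}$ in $\overline{\mb Q}_\ell$. They are non-zero and self-adjoint for the symplectic form $H$. Hence $D_j$ is a non-degenerate element of $\bigwedge^2(e_jH^1)$. This gives the parity of the rank, the relations $D_j^{g_j+1}=0$, and the integral. There are no further relations, since every non-zero ideal of the displayed ring contains $\prod_jD_j^{g_j}$.
\end{proof}

Define
\[
v\colon K_0(A)\to\Hom(R,\mb Q),\qquad v(E)(\alpha)\coloneqq\int_A\alpha\cdot\ch(E),
\]
and let $\Lambda_F$ be its image. By Lemma~\ref{lem:algebra}, the coordinates of $v(e^{x_1D_1+\dots+x_rD_r})$ are positive multiples of the monomials $x_1^{k_1}\cdots x_r^{k_r}$ with $k_j\leq g_j$. So $\Lambda_F$ is a lattice of full rank, and we may identify three spaces: central charges $Z\in\Hom(\Lambda_F,\mb C)$, classes $\alpha\in R_{\mb C}$ with $Z=\int\alpha\cdot\ch$, and polynomials $P_Z$ of multidegree at most $(g_1,\ldots,g_r)$. The value of $Z$ on a skyscraper sheaf is a positive multiple of the top coefficient of $P_Z$.

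\section{Stable polynomials}

The substitution $w_j=(x_j+i)/(x_j-i)$ maps the closed lower half-plane, together with $\infty$, onto the closed unit disc. The formula
\[
\widehat P(w)\coloneqq P(x)\prod_j(x_j-i)^{-d_j}
\]
defines a linear automorphism of the space of polynomials of multidegree at most $\mathbf d$. A polynomial $P$ is stable exactly when $\widehat P$ has no zero in the closed unit polydisc. The top coefficient of $P$ is $\widehat P(1,\ldots,1)$. Put
\[
\widetilde\St(\mathbf d)\coloneqq\left\{(P,\phi)\in\St(\mathbf d)\times\mb R\ \middle|\ \widehat P(1,\ldots,1)\in\mb R_{>0}\,e^{i\pi\phi}\right\}.
\]

Split $d_1+\dots+d_r$ variables into blocks of sizes $d_j$. The \emph{polar form} of $P$ is the unique polynomial in these variables which is multi-affine, is symmetric in each block, and becomes $P$ when all variables of the $j$-th block are set equal to $x_j$. We write $\St(1^N)$ for $\St(1,\ldots,1)$.

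\begin{lemma}\label{lem:stable}
\leavevmode
\begin{enumerate}
\item The set $\St(\mathbf d)$ is open, and $\widetilde\St(\mathbf d)$ is its universal cover.
\item If $P$ lies in the closure of $\St(\mathbf d)$ and $|P(x)|\geq c\prod_j(1+|x_j|)^{d_j}$ on $\mb R^r$ for some $c>0$, then $P$ is stable.
\item The polar form of a stable polynomial is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Openness is clear. The homotopy $\widehat P(tw)$, $0\leq t\leq1$, retracts $\St(\mathbf d)$ onto the non-zero constants. Hence $P\mapsto\widehat P(1,\ldots,1)$ is a homotopy equivalence to $\mb C^\times$.

(2) Let $P_k\to P$ with $P_k$ stable. For large $k$, the $|\widehat P_k|$ have a common positive lower bound on the torus $|w_1|=\dots=|w_r|=1$. By the maximum principle for $1/\widehat P_k$, the bound holds on the whole polydisc. It passes to the limit.

(3) The Grace--Walsh--Szeg\H o theorem says that if $f$ is symmetric and multi-affine and $w_1,\ldots,w_d$ lie in a disc, then $f(w_1,\ldots,w_d)=f(w,\ldots,w)$ for some $w$ in the same disc; see~\cite[Section 2]{BB}. Taking polar forms commutes with $P\mapsto\widehat P$, so it suffices to apply this to one block after another.
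\end{proof}

Most of the paper is spent constructing maps of the following kind.

\begin{defn}
A \emph{section} for $(A,F)$ is a continuous map $s\colon\widetilde\St(g_1,\ldots,g_r)\to\Stab_{\Lambda_F}(A)$ such that $s(P,\phi)$ has central charge $P$, and all skyscraper sheaves are $s(P,\phi)$-semistable of phase $\phi$.
\end{defn}

\part{Powers of an elliptic curve}\label{part:elliptic}

\section{Review of constructions}

\subsection{Deformation}

A stability condition $\sigma=(Z,\PP)$ with respect to $v\colon K_0(X)\to\Lambda$ is required to satisfy the support property: $\|v(E)\|\leq c|Z(E)|$ for some $c$ and all semistable $E$. Equivalently, it has a \emph{support form}. This is a quadratic form on $\Lambda_{\mb R}$ which is non-negative on the classes of semistable objects and negative definite on $\ker Z$. We call $\sigma$ numerical if $v$ factors through the numerical Grothendieck group. We write $\phi^\pm(E)$ for the extreme phases of the Harder--Narasimhan (HN) factors of $E$. The distance between two slicings is the supremum of the differences of these phases.

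\begin{theorem}[{\cite{Br07}, \cite[Theorem 1.2]{Bay}}]\label{thm:deform}
The map $\Stab_\Lambda(X)\to\Hom(\Lambda,\mb C)$ is a local homeomorphism. Let $Q$ be a support form for $\sigma$. A path of central charges which starts at that of $\sigma$, and on whose kernels $Q$ is negative definite, lifts to a path of stability conditions starting at $\sigma$ and having $Q$ as a support form.
\end{theorem}

In particular, the constant $c$ can be chosen uniformly on compact families.

\subsection{Induced stability conditions}

Let $f\colon X\to Y$ be a finite morphism of smooth projective varieties. For $\sigma=(Z,\PP)$ on $Y$, let $f^\sharp\sigma$ have central charge $Z\circ f_*$ and slices $\{E\mid f_*E\in\PP(\theta)\}$. For $\sigma$ on $X$, define $f_\sharp\sigma$ in the same way, using $f^*$.

\begin{theorem}[{\cite[Section 2]{Pol07}, \cite[Proposition 3.4]{Li26}, \cite[Section 3]{LLL}}]\label{thm:induce}
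\leavevmode
\begin{enumerate}
\item If $f_*\OO_X\otimes\PP(\theta)\subset\PP(\geq\theta)$ for all $\theta$, then $f^\sharp\sigma$ is a stability condition with respect to $v\circ f_*$.
\item If $f$ is surjective and $f^*f_*\PP(\theta)\subset\PP(\leq\theta)$ for all $\theta$, then $f_\sharp\sigma$ is a stability condition with respect to $v\circ f^*$.
\end{enumerate}
\end{theorem}

In both cases the functor takes HN filtrations to HN filtrations. So neither operation increases the distance between slicings.

A numerical stability condition on an abelian variety is invariant under translations and under $\Pic^0$, by~\cite[Theorem 3.5.1]{Pol07}. Let $f$ be an isogeny whose degree is a power of two. Then $f_*f^*E$ is a direct sum of twists of $E$ by elements of $\Pic^0$, and $f^*f_*E$ is a direct sum of translates of $E$. Hence $f^\sharp$ and $f_\sharp$ are both defined, and they are mutually inverse on slicings. Throughout, we use the multiplication map $[m]$ only for $m$ a power of two.

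The next statement is the Bayer property of~\cite{Li25,Li26}.

\begin{lemma}\label{lem:monotone}
Let $f\colon A\to B$ be a homomorphism of abelian varieties, $L$ an ample line bundle on $B$, and $(Z,\PP)$ a numerical stability condition on $A$. Then
\[
\PP(\theta)\otimes f^*L^{-1}\subset\PP(\leq\theta),\qquad\PP(\theta)\otimes f^*L\subset\PP(\geq\theta).
\]
\end{lemma}

\begin{proof}
By~\cite{Muk81}, $L^{-1}$ is the Fourier--Mukai transform of a vector bundle $M$ on $\widehat B$, placed in degree zero. Let $E$ and $G$ be semistable, with $E$ of strictly larger phase. Then
\[
\RHom(E,G\otimes f^*L^{-1})=\mathrm R\Gamma(\widehat B,\mc H\otimes M),
\]
where $\mc H$ is a perfect complex whose fibre at $N\in\Pic^0(B)$ is $\RHom(E,G\otimes f^*N)$. By invariance under $\Pic^0$, these fibres lie in positive degrees. Hence so does $\mc H$, and $\Hom(E,G\otimes f^*L^{-1})=0$. Both inclusions follow.
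\end{proof}

\subsection{Products}

Let $C$ be an elliptic curve and $Y$ a smooth projective variety with a numerical map $v\colon K_0(Y)\to\Lambda$. For $E\in D^b(Y\times C)$, let $v_1(E)$ be the class of the restriction of $E$ to a fibre $Y\times\{c\}$, and $v_2(E)$ the class of its pushforward to $Y$.

\begin{theorem}[{\cite[Proposition 4.6, Lemma 5.7, Remark 5.8]{Liu}}]\label{thm:liu}
Suppose that $Y$ has a stability condition with central charge $Z_1\colon\Lambda\to\mb Q[i]$ and support form $Q$. Then $Y\times C$ has a stability condition with respect to
\[
(u,\zeta)=(v_1,Z_1\circ v_2)\colon K_0(Y\times C)\to\Lambda\oplus Z_1(\Lambda),
\]
with central charge $\zeta-iZ_1(u)$. For every sufficiently small $\eta>0$, it has the support form $\im(Z_1(u)\bar\zeta)+\eta Q(u)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{FLZ}, \cite[Theorem 1.1]{LMPSZ}}]\label{thm:injective}
For a numerical stability condition on $C^N$, with respect to any given lattice, all skyscraper sheaves are stable of the same phase. This phase and the central charge determine the stability condition.
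\end{theorem}

\section{Multi-affine central charges}

On $C^N$ we take the product polarization and $F=\mb Q^N$. Thus $D_j$ is the class of a fibre of the $j$-th projection. The lattice $\Lambda_N\coloneqq\Lambda_F$ has coordinates $\int D_S\ch(E)$, where $S\subset\{1,\ldots,N\}$ and $D_S=\prod_{j\in S}D_j$. We use the Euclidean norm in these coordinates, and the dual Hermitian norm on central charges. This section proves the following.

\begin{prop}\label{prop:elliptic}
There is a section for $(C^N,\mb Q^N)$.
\end{prop}

\subsection{Discs of stability conditions}

The convexity used in the next proof is the one behind Laguerre's theorem on polar derivatives.

\begin{lemma}\label{lem:disc}
Let $\Delta\subset\mb C$ be a closed disc, and let $(\sigma_\lambda)_{\lambda\in\Delta}$ be a continuous family of stability conditions with central charges $Z_\lambda=Z+\lambda W$. If $G$ is $\sigma_\mu$-semistable for some $\mu\in\Delta$, then $Z_\lambda(G)\neq0$ for every $\lambda\in\Delta$.
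\end{lemma}

\begin{proof}
Suppose that there are counterexamples $(\mu,G)$. We first show that one of them minimizes $|Z_\mu(G)|$. Take a minimizing sequence $(\mu_k,G_k)$. The support property holds uniformly on $\Delta$, so we may assume that $\mu_k\to\mu$ and that the class of $G_k$ is constant. The phases of the HN factors of $G_k$ for $\sigma_\mu$ lie in intervals whose lengths tend to zero. Their central charges are therefore bounded, and their classes lie in a finite set. So $G_k$ is $\sigma_\mu$-semistable for large $k$, and $(\mu,G_k)$ is a minimizer.

Let $(\mu,G)$ be a minimizer. For a $\sigma_\mu$-semistable object $G'$, put $w(G')=W(G')/Z_\mu(G')$. The conclusion of the lemma holds for $G'$ exactly when $w(G')$ lies in
\[
\Omega\coloneqq\{w\in\mb C\mid 1+(\lambda-\mu)w\neq0\text{ for all }\lambda\in\Delta\}.
\]
The complement of $\Omega$ in $\mb P^1$ is a M\"obius image of $\Delta$ containing $\infty$. Hence $\Omega$ is a disc or a half-plane, and is convex. Now $w(G)$ is a convex combination of the values of $w$ on the Jordan--H\"older factors of $G$. So one of these factors is a counterexample, and by minimality $G$ is stable.

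Stability is an open condition~\cite[Section 9]{Br08}. We may therefore move $\mu$ slightly towards the zero of $\lambda\mapsto Z_\lambda(G)$ in $\Delta$, keeping $G$ stable. This decreases $|Z_\mu(G)|$, a contradiction.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
For $N=1$, the section is the $\widetilde{\mathrm{GL}}^+(2,\mb R)$-orbit of slope stability. Let $N\geq2$ and write $C^N=Y\times C$. Then $(v_1,v_2)$ identifies $\Lambda_N$ with $\Lambda_{N-1}\oplus\Lambda_{N-1}$.

Let $Z\in\St(1^N)$ take values in $\mb Q[i]$, and choose $\rho>0$ such that the closed ball of radius $\rho$ about $Z$ lies in $\St(1^N)$. Write
\[
Z=Z_1\circ v_2+Z_0\circ v_1,\qquad\text{so that}\qquad P_Z(x,z)=zP_{Z_1}(x)+P_{Z_0}(x).
\]
Fixing the last variable shows that $zZ_1+Z_0+W$ is stable whenever $\im z\leq0$ and $\|W\|\leq\rho$. Setting it equal to $\infty$ shows that $Z_1+W$ is stable for $\|W\|\leq\rho$. Let $\sigma_1$ be a stability condition with central charge $Z_1$ in the section for $Y$.

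\smallskip
\emph{Step 1: a support form on $Y$.}
Let $u$ be the class of a $\sigma_1$-semistable object. By induction, every disc of stable central charges through $Z_1$ lifts to a family through $\sigma_1$. Lemma~\ref{lem:disc}, applied to $Z_1+\lambda W$ with $|\lambda|\leq1$ and $\|W\|\leq\rho$, gives $|Z_1(u)|>\rho\|u\|$.

Next, $\lambda=1/(z-i)$ ranges over a closed disc as $z$ ranges over the closed lower half-plane and $\infty$. Apply the lemma to
\[
Z_1+\lambda(iZ_1+Z_0+W)=\frac{zZ_1+Z_0+W}{z-i}.
\]
We find that $zZ_1(u)+Z_0(u)+W(u)\neq0$ whenever $\im z\leq0$ and $\|W\|\leq\rho$. This says that $\im(-Z_0(u)/Z_1(u))>\rho\|u\|/|Z_1(u)|$. Combining the two inequalities, we see that
\[
Q(u)\coloneqq\im\left(Z_1(u)\overline{Z_0(u)}\right)-\rho^2\|u\|^2
\]
is a support form for $\sigma_1$.

\smallskip
\emph{Step 2: existence.}
Apply Theorem~\ref{thm:liu} with this $Q$ and with $\eta=m^{-2}$, where $m$ is a large power of two. We may assume that $\eta Q-|Z_1|^2$ is negative definite. Consider the path
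\[
Z^t=\zeta-(1-t)\,iZ_1(u)+t\eta Z_0(u),\qquad0\leq t\leq1 .
\]
On $\ker Z^t$, the support form $\im(Z_1(u)\bar\zeta)+\eta Q(u)$ equals
\[
(1-t)\left(\eta Q(u)-|Z_1(u)|^2\right)-t\eta\rho^2\|u\|^2,
\]
which is negative definite. By Theorem~\ref{thm:deform} there is a stability condition $\sigma'$ with central charge $Z^1$ and the same support form.

The isogeny $f=\mathrm{id}_Y\times[m]$ satisfies $v_1(f_*E)=m^2v_1(E)$ and $v_2(f_*E)=v_2(E)$. Hence $\sigma\coloneqq f^\sharp\sigma'$ has central charge $Z$. If $E$ is $\sigma$-semistable, evaluating the support form on $f_*E$ gives
\[
\im\left(Z_1(v_1(E))\,\overline{Z(E)}\right)\geq\rho^2\|v_1(E)\|^2 ,
\]
and therefore
\begin{equation}\label{eq:bound}
\|v_1(E)\|\leq\rho^{-2}\|Z\|\,|Z(E)|.
\end{equation}

\smallskip
\emph{Step 3: the support property on $\Lambda_N$.}
Carry out Steps 1 and 2 for each of the $N$ factors. All $N$ results are stability conditions with respect to the discrete lattice $Z(\Lambda_N)\subset\mb C$. By Theorem~\ref{thm:injective}, they agree after even shifts. So~\eqref{eq:bound} bounds every coordinate $\int D_S\ch(E)$ with $S\neq\emptyset$. The remaining coordinate appears in $Z$ with a coefficient of modulus greater than $\rho$, because a stable polynomial has non-zero top coefficient. Thus $\|v(E)\|\leq c|Z(E)|$ for all semistable $E$, where $c$ depends only on $N$, $\rho$ and an upper bound for $\|Z\|$.

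Apply Theorem~\ref{thm:deform} to the form $c^2|Z|^2-\|\cdot\|^2$. Every central charge at distance less than $1/c$ from $Z$ comes from a point of $\Stab_{\Lambda_N}(C^N)$. Rational charges are dense and $c$ is locally bounded, so the same is true of every point of $\St(1^N)$. By Theorem~\ref{thm:injective}, each $(P,\phi)$ comes from exactly one stability condition. The resulting map is continuous by Theorem~\ref{thm:deform}.
\end{proof}

\begin{corollary}\label{cor:large}
Let $U\subset\widetilde\St(1^N)$ be compact, and let $L$ be a line bundle of class $\sum_ja_jD_j$. For all large $m$ and all $\sigma\in s(U)$, the slicing of $[m]^\sharp\sigma$ satisfies $\PP(\theta)\otimes L\subset\PP((\theta-1,\theta+1))$.
\end{corollary}

\begin{proof}
We argue as in~\cite[Proposition 5.4]{Li26}. By Theorem~\ref{thm:injective}, $[m]^\sharp s(P,\phi)=s(P_m,\phi)$, where $P_m(x)=m^{2N}P(x/m^2)$. For the same reason, tensoring with $L$ carries the slicing of
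\[
s(P_m(x+a),\phi)=[m]^\sharp s(P(x+a/m^2),\phi)
\]
to that of $s(P_m,\phi)$. The distance between these two slicings is at most that between the slicings of $s(P(x+a/m^2),\phi)$ and $s(P,\phi)$. This tends to zero uniformly on $U$.
\end{proof}

\part{Maximal real multiplication}\label{part:rm}

\section{Construction of stability conditions}

In this part we assume that $\dim_{\mb Q}F=g$. Thus all $g_j$ equal one and $D_j^2=0$. Our aim is the following.

\begin{prop}\label{prop:rm}
If $\dim_{\mb Q}F=g$, there is a section for $(A,F)$.
\end{prop}

We construct the section locally, and glue the pieces in Section~\ref{sec:unique}. The gluing uses the following property.

\begin{defn}
A numerical stability condition $\sigma$ on $A$ is \emph{tame} if all skyscraper sheaves are semistable of the same phase, and there are a power $M$ of two and a very ample line bundle $L$ such that the slicing of $[M]^\sharp\sigma$ satisfies
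\begin{equation}\label{eq:tame}
\PP(\theta)\otimes L\subset\PP(\leq\theta+1)\qquad\text{for all }\theta.
\end{equation}
\end{defn}

\subsection{Products of projective spaces}

Fix $n=2g+1$, and let $\bP=(\mb P^n)^g$, with hyperplane classes $h_1,\ldots,h_g$. Let $\pi\colon C^{ng}\to\bP$ be the quotient by the group $\Gamma=((\mb Z/2)^n\rtimes\mathfrak S_n)^g$. The class $\pi^*h_j$ is twice the sum of the $n$ fibre classes in the $j$-th block. For a class $T=T(h)$ on $\bP$ with complex coefficients, put
\[
Z_T\coloneqq\int_\bP T\cdot\ch,\qquad p_T(x)\coloneqq\int_\bP T\,e^{x_1h_1+\dots+x_gh_g}.
\]
Let $\widetilde P_T$ be the polar form of $p_T(x/2)$, for $g$ blocks of size $n$, viewed as a central charge on $C^{ng}$. Its composition with $\pi^*$ is $Z_T$, since the two agree on line bundles. Replacing $T(h)$ by $T(m^2h)$ replaces $\widetilde P_T$ by its composition with $[m]_*$.

\begin{lemma}\label{lem:descent}
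Suppose that $p_T\in\St(n,\ldots,n)$. Then $\widetilde P_T$ is stable, and $\pi_\sharp s(\widetilde P_T,\phi)$ is a stability condition on $\bP$ with central charge $Z_T$. It has the support property on $K_0(\bP)$.
\end{lemma}

\begin{proof}
Stability follows from Lemma~\ref{lem:stable}(3). By Theorem~\ref{thm:injective}, $s(\widetilde P_T,\phi)$ is $\Gamma$-invariant. We use Li's filtration~\cite[Corollary 4.2 and Section 6]{Li26}, applied to each block; see~\cite[Sections 3 and 5]{LLL} for general fields. It shows that $\pi^*\pi_*E$ is an iterated extension of objects $\gamma^*E\otimes L^{-1}$, where $\gamma\in\Gamma$ and $L$ is an exterior product of effective line bundles on the factors. Lemma~\ref{lem:monotone}, applied to the projections, gives $\pi^*\pi_*\PP(\theta)\subset\PP(\leq\theta)$. So Theorem~\ref{thm:induce}(2) applies. The map $v\circ\pi^*$ is injective on $K_0(\bP)$, because every $Z_T$ factors through it.
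\end{proof}

For $\alpha=\sum_Sc_SD_S\in R_{\mb C}$ and $\epsilon>0$, put
\[
T_{\alpha,\epsilon}(h)\coloneqq e^{-i\epsilon(h_1+\dots+h_g)}\sum_Sc_S\prod_{j\in S}h_j .
\]

\begin{lemma}\label{lem:ambient}
If $\alpha\in\St(1^g)$, then $p_{T_{\alpha,\epsilon}}\in\St(n,\ldots,n)$.
\end{lemma}

\begin{proof}
The polynomial attached to $\alpha$ is a positive multiple of $P(x)=\sum_Sc_S\prod_{j\notin S}x_j$. Since $\int_{\mb P^n}h^ke^{xh}=x^{n-k}/(n-k)!$, we have
\[
p_{T_{\alpha,\epsilon}}(x)=P\left(\frac{x_1-i\epsilon}{n},\ldots,\frac{x_g-i\epsilon}{n}\right)\prod_j\frac{(x_j-i\epsilon)^{n-1}}{(n-1)!}.
\]
This is a product of stable polynomials of multidegrees $(1,\ldots,1)$ and $(n-1,\ldots,n-1)$.
\end{proof}

\subsection{Restriction and rescaling}

\begin{lemma}\label{lem:local}
Every $\alpha_0\in\St(1^g)$ has a neighbourhood which lifts to a continuous family of tame stability conditions in $\Stab_{\Lambda_F}(A)$.
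\end{lemma}

\begin{proof}
Let $U\subset\St(1^g)$ be a closed ball about $\alpha_0$. The elements $a\in F$ with $H_a\in\NS(A)\otimes\mb Z[\frac12]$ are dense in $F\otimes\mb R$. Choose totally positive such elements $a_j$ close to $e_j$, and write $\mathbf H=(H_{a_1},\ldots,H_{a_g})$. These classes are ample and generate $R$. Let $u(h)=\prod_j((1-e^{-h_j})/h_j)^{n+1}$ be the inverse of the Todd class of $\bP$. Define a linear map
\[
\Psi_m\colon R_{\mb C}\to R_{\mb C},\qquad\Psi_m(\alpha)\coloneqq T_{\alpha,\epsilon}(\mathbf H)\,u(\mathbf H/m^2).
\]
It tends to the identity as $\epsilon\to0$, $a_j\to e_j$ and $m\to\infty$. Fix $\epsilon$ and the $a_j$ so that, for all large $m$, the map $\Psi_m$ is invertible and $\Psi_m(U)$ is a neighbourhood of $\alpha_0$. It suffices to lift $\Psi_m(U)$ for one large $m$.

Choose a power $l$ of two such that each $l^2H_{a_j}$ is the class of a very ample line bundle. By generic projection, each of these embeds $A$ in $\mb P^n$. We obtain a closed embedding $\iota\colon A\to\bP$ with $\iota^*h_j=l^2H_{a_j}$. By the syzygy theorem, there is a finite resolution
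\[
0\to V_k\to\dots\to V_1\to\OO_\bP\to\iota_*\OO_A\to0
\]
by direct sums of line bundles.

Lemmas~\ref{lem:descent} and~\ref{lem:ambient} give a continuous family of stability conditions on $\bP$, indexed by $\alpha\in U$, whose central charges are defined by the classes $T_{\alpha,\epsilon}(m^2h)$. By Corollary~\ref{cor:large} we can choose $m$ so large that, throughout this family, tensoring with $\OO(h_1)$ or with any $V_j$ changes phases by less than one. Then $V_j[j]\otimes\PP(\theta)\subset\PP(\geq\theta)$ for $j\geq1$, and Theorem~\ref{thm:induce}(1) applies to $\iota$. We obtain a continuous family $\tau_\alpha$ on $A$. By Grothendieck--Riemann--Roch, the central charge of $\tau_\alpha$ is given by the class
\[
T_{\alpha,\epsilon}(m^2l^2\mathbf H)\,u(l^2\mathbf H).
\]
Since $\mathbf H$ generates $R$ and $u$ is a unit, $v(E)$ is a linear function of $[\iota_*E]\in K_0(\bP)$. So $\tau_\alpha$ has the support property on $\Lambda_F$. It satisfies~\eqref{eq:tame} with $L=\iota^*\OO(h_1)$. The functor $\pi^*\iota_*$ takes skyscraper sheaves to sheaves of finite length, so they are all $\tau_\alpha$-semistable of the same phase.

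Finally, put $M=ml$. Since $[M]^*$ acts on classes of codimension $j$ by $M^{2j}$, the central charge of $[M]_\sharp\tau_\alpha$ is $M^{2g}\Psi_m(\alpha)$. Dividing it by $M^{2g}$ gives the required family. It is tame because $[M]^\sharp$ recovers the slicing of $\tau_\alpha$.
\end{proof}

\section{Uniqueness and gluing}\label{sec:unique}

\begin{lemma}\label{lem:unique}
Two tame stability conditions on $A$ with the same central charge and the same phase of skyscraper sheaves are equal.
\end{lemma}

\begin{proof}
Call them $\sigma_1$ and $\sigma_2$, and fix a very ample $L$. If~\eqref{eq:tame} holds for a stability condition $\tau$ and an ample bundle $L'$, then by the projection formula it holds for $[m]^\sharp\tau$ and $[m]^*L'$. For large $m$ the bundle $[m]^*L'\otimes L^{-1}$ is ample, so by Lemma~\ref{lem:monotone} it also holds for $[m]^\sharp\tau$ and $L$. Since $[M]^\sharp$ is invertible on slicings, we may therefore assume that $\sigma_1$ and $\sigma_2$ themselves satisfy~\eqref{eq:tame} for $L$. Using Lemma~\ref{lem:monotone} and adjunction, both slicings then satisfy
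\begin{equation}\label{eq:shift}
\PP(\theta)\otimes L\subset\PP([\theta,\theta+1]),\qquad\PP(\theta)\otimes L^{-1}\subset\PP([\theta-1,\theta]).
\end{equation}

For a subspace $W\subset H^0(L)$, let $\mc K_W$ be the class of objects $E$ such that $w\colon E\to E\otimes L$ is zero for all $w\in W$. It is closed under truncation for either slicing. Indeed, let $E'\to E\to E''$ be a triangle with $E\in\mc K_W$, $E'\in\PP(>\theta)$ and $E''\in\PP(\leq\theta)$. The action of $w$ on $E'$ factors through a map $E'\to E''\otimes L[-1]$. Its action on $E''$ factors through a map $E'[1]\to E''\otimes L$. Both maps vanish by~\eqref{eq:shift}.

We prove that $\phi_1^\pm=\phi_2^\pm$ on $\mc K_W$, by induction on the codimension of $W$. The case $W=0$ is the lemma. If the codimension is at most one, the base locus of $W$ is empty or a single point. An object of $\mc K_W$ then has cohomology sheaves of finite length, and its HN factors are their shifts in both slicings.

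Suppose that the codimension is at least two, and let $G\in\mc K_W$ be $\sigma_1$-semistable of phase $\psi$. Choose $w\notin W$ vanishing at a point of the support of $G$. Form the triangles
\[
G\otimes L^{-1}\xrightarrow{w}G\to G',\qquad G''\to G\xrightarrow{w}G\otimes L .
\]
By Nakayama's lemma, $w$ is neither a split epimorphism nor a split monomorphism. So the maps $G\to G'$ and $G''\to G$ are non-zero. The object $G'$ is the tensor product of $G$ with the structure sheaf of the divisor of $w$, and $G''=G'\otimes L[-1]$. Hence both lie in $\mc K_{W+\langle w\rangle}$. By~\eqref{eq:shift} and induction,
\[
G'\in\PP_j([\psi,\psi+1]),\qquad G''\in\PP_j([\psi-1,\psi])\qquad\text{for }j=1,2 .
\]

Now let $E\in\mc K_W$ be $\sigma_2$-semistable of phase $\theta$. If $G$ is its first HN factor for $\sigma_1$, the composite $G''\to G\to E$ is non-zero, because the fibre of $G\to E$ lies in $\PP_1(<\psi-1)$. Hence $\psi-1\leq\theta$. If $G$ is the last factor, then $E\to G\to G'$ is non-zero for the dual reason, and $\theta\leq\psi+1$. Thus
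\begin{equation}\label{eq:near}
\mc K_W\cap\PP_2(\theta)\subset\PP_1([\theta-1,\theta+1]).
\end{equation}

Suppose that some $E\in\mc K_W$ has $\theta\coloneqq\phi_2^+(E)>\phi_1^+(E)$. Let $B\to E$ be its first HN factor for $\sigma_2$. The fibre of this map lies in $\mc K_W\cap\PP_2(<\theta-1)$, and so in $\PP_1(<\theta)$ by~\eqref{eq:near}. It follows that $B\in\PP_1([\theta-1,\theta))$. This is impossible, since $Z(B)\in\mb R_{>0}e^{i\pi\theta}$. Hence $\phi_2^+\leq\phi_1^+$ on $\mc K_W$. The dual argument gives $\phi_2^-\geq\phi_1^-$, and exchanging $\sigma_1$ and $\sigma_2$ completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rm}]
By Lemma~\ref{lem:local} and an even shift, every $(P,\phi)\in\widetilde\St(1^g)$ comes from a tame stability condition $s(P,\phi)$. By Lemma~\ref{lem:unique} it is unique. So $s$ agrees near each point with one of the continuous families of Lemma~\ref{lem:local}, up to a shift.
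\end{proof}

\part{Proof of the main theorem}\label{part:proof}

\section{Lifting from the special fibre}

Let $O$ be a complete discrete valuation ring with uniformizer $t$, algebraically closed residue field $k$, and fraction field $K$ of characteristic zero. Let $\mc X$ be smooth and projective over $O$, and let $j\colon X_k\to\mc X$ be the special fibre. Every $E\in D^b(X_K)$ has a \emph{model}, that is, an object $\mc E\in D^b(\mc X)$ with $\mc E_K\cong E$. The class of $\mc E_k=j^*\mc E$ in $K_0(X_k)$ depends only on that of $E$. Passing to finite extensions of $K$ gives the specialization map $\mathrm{sp}\colon K_0(X_{\overline K})\to K_0(X_k)$.

\begin{prop}\label{prop:lift}
Let $\sigma=(Z,\PP)$ be a stability condition on $X_k$ with respect to $v$. There is a stability condition on $X_{\overline K}$ with respect to $v\circ\mathrm{sp}$, with central charge $Z\circ\mathrm{sp}$, whose semistable objects of phase $\theta$ are those which have a model over a finite extension with special fibre in $\PP(\theta)$. It depends continuously on $\sigma$.
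\end{prop}

\subsection{Models of minimal mass}

The \emph{mass} $\mathsf m(E)$ of $E\in D^b(X_k)$ is the sum of $|Z|$ over its HN factors. The inequality in the next lemma is due to Ikeda~\cite{Ike}. We also need to know when it is strict.

\begin{lemma}\label{lem:mass}
For a triangle $B\to E\to G\xrightarrow{\delta}B[1]$ we have $\mathsf m(E)\leq\mathsf m(G)+\mathsf m(B)$. The inequality is strict if $\delta\neq0$, $G\in\PP(>\theta)$ and $B\in\PP(<\theta)$ for some $\theta$.
\end{lemma}

\begin{proof}
The function $y_\psi=\im(e^{-i\pi\psi}Z)$ is additive and non-negative on the heart $\PP((\psi,\psi+1])$. Let $\ell_\psi(E)$ be the sum of its values on the cohomology objects of $E$ for this heart. If $E$ has HN factors $E_a$ of phases $\phi_a$, then
\[
\ell_\psi(E)=\sum_a|Z(E_a)|\,|\sin\pi(\phi_a-\psi)| .
\]
So $\ell_\psi(E)$ is continuous and periodic in $\psi$, and its integral over $[0,1]$ is $\frac2\pi\mathsf m(E)$. By the long exact sequence, $\ell_\psi(G)+\ell_\psi(B)-\ell_\psi(E)$ is twice the sum of the values of $y_\psi$ on the images of the connecting maps. Integration gives the inequality.

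For the second statement take $\psi=\theta$. Then $G$ lies in degrees $\leq0$ and $B[1]$ in degrees $\geq0$, so $\delta\neq0$ implies $H^0(\delta)\neq0$. The image of $H^0(\delta)$ is a non-zero subobject of an object of $\PP((\theta,\theta+1))$, and $y_\theta$ is positive on it.
\end{proof}

By the support property, only finitely many masses lie below a given bound. So every object of $D^b(X_K)$ has a model for which $\mathsf m(\mc E_k)$ is least. We call such a model \emph{minimal}.

\begin{lemma}\label{lem:langton}
Let $\mc E$ be a minimal model, and let $G\to\mc E_k\to B$ be a triangle with $G\in\PP(>\theta)$ and $B\in\PP(<\theta)$. Then there is a triangle $\mc G\to\mc E\to\mc B$ of minimal models with $\mc G_k\cong G$ and $\mc B_k\cong B$.
\end{lemma}

\begin{proof}
Let $\mc E^1$ be the fibre of $\mc E\to j_*B$. It is a model of $\mc E_K$. Apply the octahedral axiom to $\mc E_k\to j^*j_*B\to B$, where the second map has fibre $B[1]$. This gives a triangle
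\[
B\to\mc E^1_k\to G\xrightarrow{\delta}B[1]
\]
such that $\mc E^1_k\to G\to\mc E_k$ is the restriction of $\mc E^1\to\mc E$. By minimality and Lemma~\ref{lem:mass}, $\delta=0$. Hence $\mc E^1_k\cong G\oplus B$, and $\mc E^1$ is again minimal. Repeating the construction gives a tower $\dots\to\mc E^2\to\mc E^1\to\mc E$. For $a\geq1$, the map $\mc E^{a+1}_k\to\mc E^a_k$ is the projection of $G\oplus B$ onto its first summand.

Let $\mc G$ be the homotopy limit of the tower in $D_{qc}(\mc X)$. For a line bundle $L$ on $\mc X$, the complex $\RHom(L,\mc G)$ is a homotopy limit of perfect complexes over $O$, and so is derived $t$-complete. Reduction modulo $t$ commutes with homotopy limits. Therefore the composite $\mc G_k\to\mc E^1_k\to G$ induces an isomorphism
\begin{equation}\label{eq:limit}
\RHom(L,\mc G)\otimes_Ok\cong\RHom(L_k,G).
\end{equation}
The right side is finite-dimensional, so $\RHom(L,\mc G)$ is perfect by the derived Nakayama lemma. Embed $\mc X$ in a projective space over $O$. Beilinson's resolution now shows that $\mc G$ has bounded coherent cohomology. The bundles $L_k$ generate $D^b(X_k)$, so~\eqref{eq:limit} gives $\mc G_k\cong G$, compatibly with the maps to $\mc E_k$. Let $\mc B$ be the cone of $\mc G\to\mc E$. Then $\mc B_k\cong B$.

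Let $\mc G'$ and $\mc B'$ be any models of $\mc G_K$ and $\mc B_K$. After multiplication by a power of $t$, the connecting map $\mc B_K\to\mc G_K[1]$ extends to $\mc B'\to\mc G'[1]$. Its fibre is a model of $\mc E_K$. By Lemma~\ref{lem:mass} and the minimality of $\mc E$,
\[
\mathsf m(\mc G'_k)+\mathsf m(\mc B'_k)\geq\mathsf m(\mc E_k)=\mathsf m(G)+\mathsf m(B).
\]
So $\mc G$ and $\mc B$ are minimal.
\end{proof}

\subsection{The lifted slicing}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Objects and morphisms on $X_{\overline K}$ are defined over finite extensions of $K$, and extending the field does not change the special fibre of a model. So we may enlarge $K$ whenever necessary.

For two models, $\RHom(\mc E,\mc G)$ is a perfect complex over $O$ with special fibre $\RHom(\mc E_k,\mc G_k)$. If the latter lies in positive degrees, so does the former. Hence
\begin{equation}\label{eq:semicont}
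\phi^-(\mc E_k)>\phi^+(\mc G_k)\quad\Longrightarrow\quad\Hom(\mc E_K,\mc G_K)=0 .
\end{equation}
This is the orthogonality axiom for a slicing. To obtain the HN filtration of an object, choose a minimal model and apply Lemma~\ref{lem:langton} repeatedly, with $\theta$ between consecutive phases of the special fibre. Compatibility with the central charge and the support property are inherited from $\sigma$.

By~\eqref{eq:semicont}, if $\mc E_k\in\PP([a,b])$, then the phases of $\mc E_K$ lie in $[a,b]$. So lifting does not increase the distance between slicings, and it is continuous.
\end{proof}

\section{The embedding}

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}

Let $(A,H,F)$ be as in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:spread}
There are an odd prime $p$ and a polarized abelian scheme $\mc A$ over the Witt ring $O=W(\overline{\mb F}_p)$, with a symmetric action of an order in $F$, such that $\mc A_{\overline K}$ becomes $(A,H,F)$ under an isomorphism of fields $\overline K\cong\mb C$.
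\end{lemma}

\begin{proof}
The data spread out over a finitely generated subring $S\subset\mb C$, which we may take to be smooth over $\mb Z[\frac12]$. Choose a point $S\to\overline{\mb F}_p$ and \'etale coordinates near it. Lift the values of the coordinates to elements of $O$ which are algebraically independent over $\mb Q$. Hensel's lemma gives a homomorphism $S\to O$. It is injective, since $S$ is a domain which is algebraic over the subring generated by the coordinates. Both $\overline K$ and $\mb C$ are algebraically closed extensions of $\operatorname{Frac}S$ of transcendence degree $2^{\aleph_0}$, so they are isomorphic over $S$.
\end{proof}

Let $A_0$ be the special fibre of $\mc A$. Then $F$ embeds in the symmetric part of $\End^0(A_0)$.

\begin{lemma}\label{lem:tate}
There is a commutative algebra $F'\subset\End^0(A_0)$ of dimension $g$ which contains $F$ and is fixed pointwise by the Rosati involution.
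\end{lemma}

\begin{proof}
Let $N$ be maximal among the commutative subalgebras which contain $F$ and are preserved by the involution. By positivity of the involution, $N$ has no nilpotents. Its centralizer is spanned by symmetric and skew elements, and each of these lies in $N$ by maximality. So $N$ is its own centralizer, and its dimension is the reduced degree of the semisimple algebra $\End^0(A_0)$. Since $A_0$ is defined over a finite field, Tate's theorem~\cite{Tate} says that this degree is $2g$.

It follows that $\ell$-adic $H^1$, which is a faithful module of dimension $2g$, is free of rank one over $N\otimes\overline{\mb Q}_\ell$. Let $F'$ be the fixed algebra of the involution on $N$. Each character of $F'$ has at most two extensions to $N$, so each primitive idempotent of $F'\otimes\mb R$ has rank at most two on $H^1$. By Lemma~\ref{lem:algebra} the rank is exactly two. Hence $\dim F'=g$.
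\end{proof}

\begin{prop}\label{prop:section}
There is a section for $(A,F)$.
\end{prop}

\begin{proof}
Let $D'_1,\ldots,D'_g$ be the classes on $A_0$ attached to $F'$, and let $R'$ be the corresponding algebra. The inclusion $F\subset F'$ splits $\{1,\ldots,g\}$ into blocks $J_1,\ldots,J_r$ of sizes $g_1,\ldots,g_r$. Specialization is the embedding
\[
R\to R',\qquad D_j\mapsto\sum_{a\in J_j}D'_a .
\]
Euler characteristics of twists of a model by line bundles on $\mc A$ agree on the two fibres. Therefore
\begin{equation}\label{eq:special}
\int_A\alpha\cdot\ch(E)=\int_{A_0}\alpha\cdot\ch(\mathrm{sp}\,E)\qquad\text{for }\alpha\in R_{\mb C}.
\end{equation}

Let $\alpha\in R_{\mb C}$ have polynomial $P$. Regarded as an element of $R'_{\mb C}$, it has the polynomial
\[
P'(y)=\int_{A_0}\alpha\cdot e^{y_1D'_1+\dots+y_gD'_g}.
\]
By Lemma~\ref{lem:algebra}, $P'$ is multi-affine and symmetric in each block. It becomes $P$ when $y_a=x_j$ for $a\in J_j$. So $P'$ is the polar form of $P$. By Lemma~\ref{lem:stable}(3), we obtain a continuous map $\widetilde\St(g_1,\ldots,g_r)\to\widetilde\St(1^g)$.

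Compose this map with the section for $(A_0,F')$ of Proposition~\ref{prop:rm}, and then with the lifting of Proposition~\ref{prop:lift}. The result is a continuous family of stability conditions on $A$. By~\eqref{eq:special} their central charges are the given $\alpha$, and the support property on $\Lambda_{F'}$ implies the support property on $\Lambda_F$. The skyscraper sheaf at the origin has the structure sheaf of the zero section as a model, so it is semistable of phase $\phi$. By invariance under translations, so are all skyscraper sheaves.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be the section of Proposition~\ref{prop:section}. It is injective, since $s(P,\phi)$ determines $P$ and $\phi$. It is a local homeomorphism by Theorem~\ref{thm:deform}. So it is an embedding with open and connected image, and it remains to show that the image is closed.

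Suppose that $s(P_k,\phi_k)$ converges to $\sigma$, with central charge $P$. Then $P_k\to P$, and the $\phi_k$ converge to the phase $\phi$ of the skyscraper sheaves for $\sigma$. For every $a\in F$ there is a simple semi-homogeneous bundle whose Chern character is a positive multiple of $e^{H_a}$, by~\cite{Muk78}. Such bundles are semistable for every numerical stability condition, by~\cite[Proposition 3.1.4]{Pol14}. The support property for $\sigma$ therefore gives a constant $c>0$ with
\[
|P(x)|\geq c\prod_j(1+|x_j|)^{g_j}
\]
for all $x$ in the image of $F$ in $\mb R^r$. This image is dense, so the inequality holds on $\mb R^r$. By Lemma~\ref{lem:stable}(2), $P$ is stable. Hence $\sigma=s(P,\phi)$, by the continuity of $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\End^0(A)$ is commutative, its symmetric elements form an algebra $F$, and the $H_a$ exhaust $\NS(A)_{\mb Q}$. If the algebraic classes are generated by divisors, then $R$ contains all of them. So $\Lambda_F$ is the numerical Grothendieck group, and Theorem~\ref{thm:main} applies.

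A simple complex abelian variety of odd prime dimension has commutative endomorphism algebra by Albert's classification~\cite[\S21]{Mum}. Its Hodge classes are generated by divisors by the theorem of Tankeev and Ribet~\cite{Tan,Rib}. In case (2), the same statement about Hodge classes is proved in~\cite{Rib}.
\end{proof}

\end{document}
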